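\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Om}{\Omega}
\newcommand{\Mtil}{\widetilde{M}}
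\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\FAW}{\mathrm{FAW}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bd}{\mathrm{b}}
\newcommand{\Iac}{I_{\mathrm{ac}}}
\newcommand{\Isc}{\R_{\mathrm{sc}}}
\newcommand{\iso}{\cong_{\mathrm{sp}}}

\begin{document}

\begin{center}
{\Large\bf Complete invariants for free Araki-Woods factors\\[0.5ex] and their Borel complexity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We classify all free Araki-Woods factors up to isomorphisms preserving the free quasi-free state. We classify them up to arbitrary isomorphisms when the almost periodic part of the representation has dimension at least two, and also for a generic spectral measure. It follows that state preserving isomorphism, as well as isomorphism within the first of these classes, is Borel bireducible with equivalence of measures.
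\end{abstract}

\section{Introduction}

The amenable factors of type III$_0$ are completely classified by their flow of weights \cite{Co75,Kr74}, and yet ergodic flows cannot be classified by countable structures \cite{FW03}. These two theorems complement each other: once a complete invariant is known, the difficulty of a classification problem can be read off from the invariant. The aim of this paper is to obtain such a picture for \emph{free Araki-Woods factors}, with a measure class on $\R$ in the role of the flow.

Shlyakhtenko \cite{Sh96} constructed the free Araki-Woods factor $\Gamma(\mu,m)$ from an orthogonal representation of $\R$ with spectral measure $\mu$ and multiplicity function $m$. It carries a canonical state, the \emph{free quasi-free state}. The type III factors with $\mu$ atomic were classified in \cite{Sh96}. Other free Araki-Woods factors were distinguished by their $\tau$-invariant or their continuous core, see \cite{Sh97,Sh02,Ha15}. The strongest classification theorem so far is due to Houdayer, Shlyakhtenko and Vaes \cite{HSV16}. When $\mu$ has an atom outside $0$, they show that the class of
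$$\mu^\infty = \sum_{k \geq 0} 2^{-k-1} \mu^{*k}$$
is an isomorphism invariant, and that it is complete among those $\mu$ whose continuous part satisfies $\mu_c * \mu_c \prec \mu_c$. They also point out that no conjectural classification was available in general. Their invariant was recently extended to $q$-Araki-Woods factors in \cite{Is26}. Using \cite{HSV16}, Sasyk, T\"{o}rnquist and Vaes \cite{STV17} proved that equivalence of measures is Borel reducible to isomorphism of free Araki-Woods factors, which is therefore not classifiable by countable structures. No upper bound for the complexity is given there.

The invariant that turns out to be complete lies between $\mu$ and $\mu^\infty$. It is the class of
\begin{equation}\label{eq.sharp}
\mu^\sharp = \int_\R \mu^\infty \wedge (\delta_e * \mu) \, d\mu^\infty(e) \; ,
\end{equation}
where $\wedge$ is the infimum of two measures, together with a multiplicity function $m^\sharp$. Our first main result, Theorem \ref{thm.states}, says that $(\mu^\sharp,m^\sharp)$ classifies \emph{all} free Araki-Woods factors up to state preserving isomorphism. One consequence is that all free Araki-Woods factors with absolutely continuous spectral measure are isomorphic.

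Our second main result, Theorem \ref{thm.factors}, concerns arbitrary isomorphisms. When $\mu$ has an atom outside $0$, the class of $\mu^\sharp$ is a complete invariant, with no condition on $\mu_c$. When $0$ is the only atom and $m(0) \geq 2$, the complete invariant is $(\mu^\sharp,m^\sharp)$, with $m^\sharp$ taken up to a scalar multiple. For a comeager set of nonatomic measures $\mu$, the complete invariant is $(\mu^\sharp,m^\sharp)$. In Theorem \ref{thm.borel}, we deduce that the lower bound of \cite{STV17} is \emph{sharp} for the factors whose representation has an almost periodic part of dimension at least two, a class containing the range of the reduction in \cite[Theorem 2.2]{STV17}. It is also sharp for state preserving isomorphism of all free Araki-Woods factors.

We do not obtain a classification of all free Araki-Woods factors up to arbitrary isomorphism. Theorem \ref{thm.factors} leaves out the representations whose almost periodic part is one-dimensional, and many weakly mixing ones, including the mixing ones. For these, our invariant gives a sufficient condition for isomorphism. We do not know whether the isomorphism relation on the whole space is Borel.

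The isomorphisms are constructed in Section \ref{sec.absorption} by a change of generators in an operator valued semicircular system. Such systems were introduced in \cite{Sh97}, and a nontracial theory is developed in \cite{KW24}. The invariance of $\mu^\sharp$ is proved in Section \ref{sec.rigidity}. It combines the easy half of the operator valued Haagerup inequality (cf.\ \cite{Bu99,No03}) with an argument in the style of Steinhaus and Mackey-Weil. In Section \ref{sec.states}, we pass from arbitrary to state preserving isomorphisms. There we follow the strategy of \cite{HSV16}, using Popa's spectral gap argument \cite{Po06} and the deformation of \cite{HR10}. The recent theorem that $L(\F_n) \cong L(\F_\infty)$ for $n \geq 2$, due to OpenAI \cite{OAI26} and reproved in \cite{Sh26}, is needed only when $0$ is the only atom and $2 \leq m(0) < \infty$.

\section{Classification of free Araki-Woods factors}\label{sec.classification}

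Hilbert spaces are separable and inner products are linear in the first variable. Apart from the Lebesgue measure $\lambda$, all measures are finite Borel measures. We write $\prec$ for absolute continuity, $\approx$ for mutual absolute continuity and $\mu^\op$ for the reflection of $\mu$. Radon-Nikodym derivatives and infima of Borel families of measures are always chosen jointly Borel, which is possible by martingale convergence along dyadic partitions.

We view an orthogonal representation of $\R$ as a complex Hilbert space $H$ with a unitary group $U_t = \exp(itA)$ and a conjugation $J$ satisfying $JAJ = -A$. It is determined by the class of a symmetric probability measure $\mu$ and a symmetric multiplicity function $m : \R \to \{1,2,\ldots,\infty\}$. We write $H_B = 1_B(A)H$, $H_0 = H_{\{0\}}$ and $H^\bd = \bigcup_R H_{[-R,R]}$. Every unitary representation $K$ gives an orthogonal representation $K \oplus \overline{K}$. Put $\Delta = \exp(A)$, $S = J\Delta^{1/2}$ and $F = S^* = J\Delta^{-1/2}$. Let $\ell(\xi)$ and $r(\xi)$ be the left and right creation operators on the full Fock space $\cF(H)$. Then $\Gamma(H) = \Gamma(\mu,m)$ is generated by the operators
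$$W(\xi) = \ell(\xi) + \ell(S\xi)^* \; , \quad \xi \in H^\bd \; ,$$
and the free quasi-free state $\vphi$ is given by the vacuum vector $\Om$. We write $\iso$ for state preserving isomorphism. A corner by a projection in the centralizer is equipped with the normalized restriction of the state.

We recall the following from \cite{Sh96,Va04,HR10}. The vector $\Om$ is cyclic and separating. On $H^{\ot k}$, the modular operator is $\Delta^{\ot k}$ and the modular conjugation is $J^{\ot k}$ composed with reversal of the tensor factors. We keep the notation $A,\Delta,J,S,F$ for the corresponding operators on $\cF(H)$. The commutant of $\Gamma(H)$ is generated by the operators $W_r(\xi) = r(\xi) + r(F\xi)^*$. We have $\Gamma(H \oplus G) \iso \Gamma(H) * \Gamma(G)$. If $\dim H \geq 2$, then $\Gamma(H)$ is a factor, which is $L(\F_{\dim H})$ when $A = 0$ and of type III otherwise. The term free Araki-Woods factor always refers to this case. Finally, every $w \in (H_{[-R,R]})^{\ot k}$ is of the form $W(w)\Om$, where $W(w) \in \Gamma(H)$ is given by the Wick formula
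\begin{equation}\label{eq.wick}
W(w) = \sum_{j+l=k} w^{j,l} \ot 1 \; , \qquad \langle w^{j,l} \eta, \zeta \rangle = \langle w, \zeta \ot F\eta \rangle \; .
\end{equation}
Here $w^{j,l} : H^{\ot l} \to H^{\ot j}$, and $w^{j,l} \ot 1$ acts on the first $l$ tensor factors and kills shorter tensors.

If $\mu$ has no atom outside $0$, the $\Delta$-invariant vectors are those of $\cF(H_0)$. The centralizer of $\vphi$ is then $\Gamma(H_0)$. It is trivial, diffuse abelian or a II$_1$ factor according as $\dim H_0$ is $0$, $1$ or at least $2$.

\begin{definition}
We call $(\mu,m)$ \emph{exceptional} if $0$ is the only atom of $\mu$ and $m(0) \geq 2$.

Define $\mu^\sharp$ by \eqref{eq.sharp}, and define $\mu^\flat$ by the same integral taken over $\R \setminus \{0\}$. Note that $\mu^\sharp \approx \mu + \mu^\flat$. If $\mu$ has an atom outside $0$, we put $m^\sharp = \infty$ everywhere. Otherwise, we put $m^\sharp(x) = \infty$ if $(d\mu^\flat/d\mu^\sharp)(x) > 0$, we put $m^\sharp(0) = \infty$ if $(\mu,m)$ is exceptional, and $m^\sharp = m$ at all other points.
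\end{definition}

The class of $\mu^\sharp$ only depends on the class of $\mu$. If $\mu$ has a nonzero absolutely continuous part $\mu_{\rm ac}$, then $\mu_{\rm ac} * \mu_{\rm ac}$ has a density that is positive near $0$, so that $\lambda \prec \mu^\infty$. Therefore,
\begin{equation}\label{eq.ac}
\mu_{\rm ac} \neq 0 \quad\Longrightarrow\quad \lambda \prec \mu^\flat \; .
\end{equation}

\begin{theorem}\label{thm.states}
Two free Araki-Woods factors satisfy $\Gamma(\mu,m) \iso \Gamma(\nu,n)$ if and only if $\mu^\sharp \approx \nu^\sharp$ and $m^\sharp = n^\sharp$ almost everywhere.
\end{theorem}

We call $\mu$ \emph{split} if there are probability measures $\sigma_1,\sigma_2 \prec \mu$ such that, for every $\eps > 0$, every $t \in \R$ can be written as $t_1 + t_2$ with $|1 - \widehat{\sigma_i}(t_i)| < \eps$ for $i = 1,2$. Here $\widehat{\sigma}(t) = \int \exp(itx) \, d\sigma(x)$. In the terminology of \cite{STV17}, any two neighborhoods of $0$ for the topologies $\tau(\sigma_1)$ and $\tau(\sigma_2)$ add up to $\R$. By Lemma \ref{lem.generic} below, the generic symmetric probability measure is nonatomic and split.

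\begin{theorem}\label{thm.factors}
Let $M = \Gamma(\mu,m)$ and $N = \Gamma(\nu,n)$ be free Araki-Woods factors.
\begin{enumerate}
\item If $\mu$ has an atom outside $0$, then $M \cong N$ if and only if $\mu^\sharp \approx \nu^\sharp$.
\item If $(\mu,m)$ is exceptional, then $M \cong N$ if and only if $\mu^\sharp \approx \nu^\sharp$ and there are integers $c,d \geq 1$ with $c \, m^\sharp = d \, n^\sharp$ a.e.
\item If $\mu$ is nonatomic and split, then $M \cong N$ if and only if $\mu^\sharp \approx \nu^\sharp$ and $m^\sharp = n^\sharp$ a.e.
\end{enumerate}
\end{theorem}

Cases 1 and 2 together are precisely the representations whose almost periodic part has dimension at least two. Both theorems follow from the next three propositions, which we prove in Sections \ref{sec.absorption}, \ref{sec.rigidity} and \ref{sec.states}.

\begin{proposition}\label{prop.absorption}
We always have $\Gamma(\mu,m) \iso \Gamma(\mu^\sharp,m^\sharp)$. If $(\mu,m)$ is exceptional with $m(0) = \infty$, then $\Gamma(\mu,m) \cong \Gamma(\mu,c\,m)$ for every integer $c \geq 1$.
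\end{proposition}

\begin{proposition}\label{prop.rigidity}
Let $p_1,p_2$ be nonzero projections in the centralizers of $M_1 = \Gamma(\mu,m)$ and $M_2 = \Gamma(\nu,n)$. Assume that $p_1 = p_2 = 1$, or that both $(\mu,m)$ and $(\nu,n)$ are exceptional. If $p_1M_1p_1 \iso p_2M_2p_2$, then $\mu \prec \nu^\sharp$ and $\vphi(p_1)^{-2} \, m \leq \vphi(p_2)^{-2} \, n^\sharp$ holds $\mu$-a.e.
\end{proposition}

\begin{proposition}\label{prop.unique}
Assume that $\mu$ is nonatomic and split, or that $(\mu,m)$ is exceptional with $m(0) = \infty$. If $M_1 = \Gamma(\mu,m)$ is isomorphic to a free Araki-Woods factor $M_2$, there are nonzero projections $p_i$ in the centralizers such that $p_1M_1p_1 \iso p_2M_2p_2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.states}]
The condition is sufficient by Proposition \ref{prop.absorption}. Conversely, if $\Gamma(\mu,m) \iso \Gamma(\nu,n)$, then also $\Gamma(\mu^\sharp,m^\sharp) \iso \Gamma(\nu,n)$. Proposition \ref{prop.rigidity} gives $\mu^\sharp \prec \nu^\sharp$ and $m^\sharp \leq n^\sharp$. We conclude by symmetry.
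\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.factors}]
The measure $\mu^\sharp$ has an atom outside $0$ if and only if $\mu$ has one. So all three conditions are sufficient by Proposition \ref{prop.absorption}.

Assume that $M \cong N$. By \cite[Theorem A]{HSV16}, if one of $\mu,\nu$ has an atom outside $0$, then $M \iso N$, and Theorem \ref{thm.states} applies. So assume that neither has such an atom.

In case 3, the centralizer of $M$ is trivial. By Proposition \ref{prop.unique}, the centralizer of $N$ has a minimal projection, so it is trivial too. Hence $M \iso N$ and Theorem \ref{thm.states} applies again.

In case 2, Propositions \ref{prop.absorption} and \ref{prop.unique} give $p_1Mp_1 \iso p_2Np_2$. The centralizer of $N$ then has a corner that is a II$_1$ factor, so $(\nu,n)$ is exceptional. As in the previous proof, we apply Proposition \ref{prop.rigidity} twice, replacing first $M$ by $\Gamma(\mu^\sharp,m^\sharp)$ and then $N$ by $\Gamma(\nu^\sharp,n^\sharp)$. We get $\mu^\sharp \approx \nu^\sharp$ and $\vphi(p_1)^{-2} m^\sharp = \vphi(p_2)^{-2} n^\sharp$ a.e. So either both functions are infinite a.e., or $\vphi(p_1)^2/\vphi(p_2)^2$ is rational.
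\end{proof}

\begin{lemma}\label{lem.generic}
The nonatomic split measures form a comeager subset of the symmetric probability measures on $\R$, equipped with the weak topology.
\end{lemma}
\begin{proof}
Fix nonzero $f_1,f_2 \in C_c((0,\infty))_+$ with disjoint supports. The generic $\mu$ is nonatomic and satisfies $\int f_i \, d\mu > 0$. Given $t \in \mathbb{Q}$ and $k \geq 1$, consider the set of $\mu$ for which there is a $t_1 \in \R$ with
$$\int \bigl( f_1(x) \, |1 - \exp(it_1x)| + f_2(x) \, |1 - \exp(i(t-t_1)x)| \bigr) \, d\mu(x) < 1/k \; .$$
This set is open. By Kronecker's theorem, it contains every finitely supported $\mu$ whose positive atoms are rationally independent, so it is dense. Intersect these sets and take $\sigma_i$ proportional to $f_i\mu$. Irrational $t$ are handled by uniform continuity of $\widehat{\sigma_2}$.
\end{proof}

\begin{remark}\label{rem.examples}
(a) If $\mu \prec \lambda$, then $\mu^\sharp \approx \mu^\flat \approx \lambda$ by \eqref{eq.ac}. So $\Gamma(\mu,m) \iso \Gamma(\lambda,\infty)$ for every $m$.

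(b) If $\mu$ is singular, so is $\mu^\sharp$. Taking $\mu$ singular with an atom outside $0$ and with $\lambda \prec \mu^\infty$, we see that the class of $\mu^\infty$ is not a complete invariant. Singular and Lebesgue spectrum were distinguished earlier in \cite{Sh02,Ha15} by entropy methods.

(c) The measure $\mu^\flat$ can be nonzero for $\mu$ singular and nonatomic. Let $\sigma$ and $\sigma'$ be the laws of $\sum_{j \geq 1} k_j 2^{-j^3}$, where the $k_j$ are independent and uniform in $\{-2^j,\ldots,2^j\}$, resp.\ in $\{-1,1\}$. Then $\|\sigma \wedge (\delta_e * \sigma)\| \geq \prod_j (1 - 2^{-j-1}) > 0$ for $\sigma'$-a.e.\ $e$, and we can take $\mu = (\sigma + \sigma')/2$.

(d) Let $C \subset (0,\infty)$ be a Cantor set that is a Kronecker set, meaning that every continuous unimodular function on $C$ is a uniform limit of characters. Such sets exist and are rationally independent \cite[Theorems 5.1.4 and 5.2.2]{Ru62}. Every nonatomic $\mu$ with $\mu(C) > 0$ is split: partition $C$ into two clopen sets of positive measure and approximate the function that is $1$ on the first and $\exp(itx)$ on the second. Assume moreover that $\mu$ is carried by $C \cup -C$. A sum of $k+1$ points of this set with distinct absolute values determines these points up to order. So the measures $\kappa_{k,t} \leq \mu^k$ in the proof of Lemma \ref{lem.splitting} below are a.e.\ finitely supported, hence zero, and $\mu^\flat = 0$. It follows that $\Gamma(\nu,n) \cong \Gamma(\mu,m)$ only if $\nu \approx \mu$ and $n = m$ a.e. In this case, the factor remembers the representation.
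\end{remark}

\section{Borel complexity of the isomorphism relation}

In \cite[Section 2]{STV17}, the standard Borel space $\FAW$ of free Araki-Woods factors is parametrized injectively by the pairs $(J,T)$, with $T = (1+\Delta)^{-1}$, acting on a fixed infinite dimensional Hilbert space. Denote by $\FAW_2 \subset \FAW$ the set of factors whose representation has an almost periodic part of dimension at least two. Equivalence of measures is the Borel equivalence relation $\approx$ on $\Prob(X)$. Up to Borel isomorphism, it does not depend on the uncountable standard Borel space $X$. It is not classifiable by countable structures \cite{KS99}.

\begin{theorem}\label{thm.borel}
The set $\FAW_2$ is Borel. Both $(\FAW_2,\cong)$ and $(\FAW,\iso)$ are Borel bireducible with equivalence of measures. In particular, they are Borel equivalence relations.

Moreover, there is a Borel map $\Xi : \FAW \to \Prob(X)$ such that $M \cong N \Leftrightarrow \Xi(M) \approx \Xi(N)$ whenever $M$ falls under one of the three cases of Theorem \ref{thm.factors} and $N \in \FAW$ is arbitrary.
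\end{theorem}

\begin{proof}
Fix an orthonormal basis $(\xi_i)_{i \geq 1}$. The spectral measures $\mu_{ij}(B) = \langle 1_B(A)\xi_i,\xi_j \rangle$ are Borel functions of $(J,T)$. Let $\mu$ be the symmetrization of $\sum_i 2^{-i}\mu_{ii}$. Then $m(x)$ is the rank of the matrix $\bigl((d\mu_{ij}/d\mu)(x)\bigr)_{i,j}$, which is jointly Borel in $x$ and $(J,T)$. The atomic part of a measure is a Borel function of that measure. Hence $\FAW_2$ is Borel, and $\mu^\sharp$, $\mu^\flat$ and $m^\sharp$ depend on $(J,T)$ in a Borel way.

Put $X = \R \times \{1,2,\ldots,\infty\}$ and let $\Xi_0(M)$ be the normalized image of $\mu^\sharp$ under $x \mapsto (x,m^\sharp(x))$. By Theorem \ref{thm.states}, $\Xi_0$ is a Borel reduction of $\iso$ to $\approx$. Define $\Xi$ in the same way, except that for exceptional $(\mu,m)$, we first divide $m^\sharp$ by the greatest common divisor of its finite essential values, if there are any. By Theorem \ref{thm.factors}, $\Xi$ has the required property.

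In the other direction, \cite[Theorem 2.2]{STV17} gives a Borel reduction $\Theta$ of $\approx$ on the nonatomic probability measures on the Cantor set to $(\FAW,\cong)$. The spectral measures constructed there have an atom outside $0$. So $\Theta$ takes values in $\FAW_2$ and, by \cite[Theorem A]{HSV16}, it is also a reduction to $\iso$. The restriction to nonatomic measures is harmless, since we can multiply every measure with the Lebesgue measure on $[0,1]$ and apply a Borel isomorphism.
\end{proof}

\section{Free absorption}\label{sec.absorption}

Let $Q$ be a von Neumann algebra with a faithful normal state and let $K$ be a unitary representation of $\R$. We put
$$X_Q(K) = L^2(Q) \ot K \ot L^2(Q) \; .$$
The algebra $Q$ acts from the left on the first leg and from the right on the last leg, and $\R$ acts by $\Delta^{it} \ot U_t \ot \Delta^{it}$. An \emph{intertwiner} is a bounded operator commuting with these three actions. Before proving Proposition \ref{prop.absorption}, we need three lemmas. The first says that a free product with a free Araki-Woods factor only depends on this bimodule.

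\begin{lemma}\label{lem.generators}
Put $P = \Gamma(H)$ and $M = \Gamma(H \oplus K \oplus \overline{K})$. Let $p = 1$, or assume that $H = H_0$ has dimension at least two and let $p \in P$ be any nonzero projection. Put $Q = pPp$. If there is a unitary intertwiner $X_Q(K') \to pX_P(K)p$, then $pMp \iso Q * \Gamma(K' \oplus \overline{K'})$.
\end{lemma}
\begin{proof}
Put $G = K \oplus \overline{K}$ and $G' = K' \oplus \overline{K'}$. Grouping consecutive tensor factors from $H$ gives
$$\cF(H \oplus G) = \bigoplus_{k \geq 0} L^2(P) \ot (G \ot L^2(P))^{\ot k} \; .$$
We call $k$ the degree. The part of degree one is $X_P(G)$. The algebra $P$ acts on the first leg. The commutant $M'$ is generated by $P'$, acting on the last leg, and the $W_r(\zeta)$ with $\zeta \in G^\bd$.

If $v$ is the given unitary, then $u = v \oplus JvJ : X_Q(G') \to pX_P(G)p$ is a unitary intertwiner that commutes with $J$, and thus with $S$. Let $\Om_p = \vphi(p)^{-1/2}p\Om$ and let $\vphi_p$ be its vector state. For $\eta \in (G')^\bd$, the map $\xi \mapsto u(\Om_p \ot \eta \ot \xi)$ on $L^2(Q) = pL^2(P)p$ is right $Q$-modular. Since $p$ has central support one, it extends uniquely to a bounded right $P$-modular map $Z_\eta : L^2(P) \to pX_P(G)$ vanishing on $(1-p)L^2(P)$. For $q \in Q$, the operator $Z_\eta^* q Z_{\eta'}$ belongs to $pPp$ and can be computed on $L^2(Q)$. Let $\ell_\eta$ be the operator on $\cF(H \oplus G)$ given by applying $Z_\eta$ to the first leg. We find that
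\begin{equation}\label{eq.toeplitz}
\ell_\eta^* \, q \, \ell_{\eta'} = \vphi_p(q) \, \langle \eta',\eta \rangle \, p \quad\text{and}\quad \ell_\eta^* \, q \, \Om_p = 0 \; .
\end{equation}

We claim that $x_\eta = \ell_\eta + \ell_{S\eta}^*$ belongs to $pMp$. It commutes with $P'$. For $\zeta \in G^\bd$, the operator $\ell_\eta$ commutes with $r(\zeta)$, and it commutes with $r(\zeta)^*$ in degree at least one. So $[x_\eta,W_r(\zeta)]$ vanishes in degree at least one and equals $Z_{S\eta}^* r(\zeta) - r(F\zeta)^* Z_\eta$ in degree zero. Take $a,b \in P'$ and put $y = a^* W_r(\zeta) b \in M'$. Then
$$\langle [x_\eta,W_r(\zeta)] \, b\Om, a\Om \rangle = \langle y\Om, Z_{S\eta}\Om \rangle - \langle Z_\eta\Om, y^*\Om \rangle = 0 \; ,$$
because $Z_{S\eta}\Om = SZ_\eta\Om$ and $y^*\Om = S^*y\Om$. The claim follows.

The relations \eqref{eq.toeplitz} determine all mixed moments of $Q$ and the $\ell_\eta,\ell_\eta^*$ in the vector $\Om_p$. They are also satisfied by the creation operators $\ell(\eta)$ in the representation of $Q * \Gamma(G')$ on $\bigoplus_k L^2(Q) \ot (G' \ot L^2(Q))^{\ot k}$. So the von Neumann algebra $N \subset pMp$ generated by $Q$ and the $x_\eta$ satisfies $N \iso Q * \Gamma(G')$.

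Since $\Delta^{it}x_\eta\Om = x_{U_t\eta}\Om$, the algebra $N$ is invariant under the modular group. So there is a state preserving conditional expectation $pMp \to N$. The vectors $qx_\eta q'\Om$ span a dense subspace of the range $pX_P(G)p$ of $u$. Hence $N$ contains $aW(\xi)b$ for all $a \in pP$, $b \in Pp$ and $\xi \in G^\bd$. Since $1$ is a finite sum of elements $v_jv_j^*$ with $v_j \in Pp$, these operators together with $Q$ generate $pMp$.
\end{proof}

Let $\nu$ be a nonzero, nonatomic, symmetric measure of mass at most one and put $\beta = \sum_{k \geq 1} 2^{-k}\nu^{*k}$. We say that measures $\sigma_1$ and $\sigma_2$ are \emph{linked} if the set of $e$ with $\delta_e * \sigma_1 \not\perp \sigma_2$ has positive $\beta$-measure. For $y \in \R^k$, we write $s(y) = y_1 + \cdots + y_k$.

\begin{lemma}\label{lem.intertwiners}
Let $H$ have spectral measure $\nu$. Put $P = \Gamma(H)$ and $X(\sigma) = X_P(L^2(\sigma))$.
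\begin{enumerate}
\item If every nonzero $\sigma' \prec \sigma_2$ is linked to $\sigma_1$, then $X(\sigma_2)$ embeds into $X(\sigma_1)^{\oplus\infty}$.
\item If every nonzero $\sigma' \prec \sigma$ is linked to itself, then $X(\sigma) \cong X(\sigma)^{\oplus\infty}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every intertwiner $x : X(\sigma_1) \to X(\sigma_2)$ belongs to $P' \ovt B(L^2(\sigma_1),L^2(\sigma_2)) \ovt P$. Conjugation by $\Delta^{it} \ot 1 \ot \Delta^{it'}$ defines an action $\gamma$ of $\R^2$ on the intertwiners. Since $\nu$ is nonatomic, $\C\Om$ is the space of $\Delta$-invariant vectors in $L^2(P)$. So the averages of $\gamma_{t,t'}(x)$ over $[0,N]^2$ converge $\sigma$-weakly to $E(x) = (\omega_\Om \ot \id \ot \omega_\Om)(x)$. When $\sigma_1 = \sigma_2$, the operator $E(x)$ commutes with all $U_t$ and thus belongs to $L^\infty(\sigma_1)$.

We next construct intertwiners. Let $g_e$ be the density of the part of $\delta_e * \sigma_1$ that is absolutely continuous w.r.t.\ $\sigma_2$. Define the contractions
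$$\Pi(e) : L^2(\sigma_1) \to L^2(\sigma_2) : (\Pi(e)f)(x) = g_e(x)^{1/2} f(x-e) \; .$$
Then $U_t\Pi(e) = \exp(ite)\,\Pi(e)U_t$, and $\langle \Pi(e)1,1 \rangle > 0$ if $\delta_e * \sigma_1 \not\perp \sigma_2$.

Embed $L^2(\nu) \subset H$ such that $(Jf)(y) = \overline{f(-y)}$. Fix a bounded Borel set $B \subset \R^k$. For $w \in L^2(\nu^k)$ supported in $B$, the operator $w^{j,l}$ in \eqref{eq.wick} is the integral operator with kernel
$$(y,y') \mapsto \exp(-s(y')/2) \; w(y_1,\ldots,y_j,-y'_l,\ldots,-y'_1) \; .$$
Substitute for $w$ the operator valued function $1_B(y)\Pi(-s(y))$. The resulting kernels are uniformly bounded, so \eqref{eq.wick} defines a bounded operator $T$. Its slices are Wick operators, so that $T \in B(L^2(\sigma_1),L^2(\sigma_2)) \ovt P$. The vector $T(f \ot \Om)$ is the function $y \mapsto 1_B(y)\Pi(-s(y))f$. Since $\Om$ is separating, it follows that $T$ commutes with $U_t \ot \Delta^{it}$. Acting on the last two legs, $T$ is thus an intertwiner. The mirror construction with right Wick operators gives an intertwiner $T'$ acting on the first two legs. Put $\xi_i = \Om \ot 1 \ot \Om \in X(\sigma_i)$. Since $W(w)^*\Om = Sw$ and $W_r(w)^*\Om = Fw$, we get
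\begin{equation}\label{eq.norms}
\begin{split}
\|T\xi_1\|^2 = \|T'\xi_1\|^2 &= \int_B \|\Pi(-s(y))1\|^2 \, d\nu^k(y) \; , \\
\|T^*\xi_2\|^2 &= \int_B \exp(s(y)) \, \|\Pi(-s(y))^*1\|^2 \, d\nu^k(y) \; , \\
\|(T')^*\xi_2\|^2 &= \int_B \exp(-s(y)) \, \|\Pi(-s(y))^*1\|^2 \, d\nu^k(y) \; .
\end{split}
\end{equation}
In particular, linked measures admit a nonzero intertwiner.

1.\ The projection onto the largest part of $X(\sigma_2)$ that is disjoint from $X(\sigma_1)$ is $\gamma$-invariant, so it belongs to $L^\infty(\sigma_2)$. Its range is of the form $X(\sigma')$ with $\sigma' \prec \sigma_2$. Then $\sigma'$ is not linked to $\sigma_1$, and $\sigma' = 0$.

2.\ We have to show that the von Neumann algebra of self-intertwiners of $X(\sigma)$ is properly infinite. If not, it has a normal tracial state $\tau$. Averaging over $\gamma$ shows that $\tau \circ E$ is tracial as well. The restriction of $\tau$ to $L^\infty(\sigma)$ is given by a probability measure $\sigma' \prec \sigma$. Then $\Om \ot 1 \ot \Om$ is a trace vector for the self-intertwiners of $X(\sigma')$. So for $\sigma_1 = \sigma_2 = \sigma'$, all the quantities in \eqref{eq.norms} are equal. Taking $B$ inside $\{s > 0\}$ or inside $\{s < 0\}$, we conclude that $\Pi(e)^*1 = 0$ for $\beta$-a.e.\ $e$. So $\sigma'$ is not linked to itself, a contradiction.
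\end{proof}

When multiplicities are finite, the generators that are translated have to be kept apart from those that perform the translation. The next lemma shows that this costs nothing.

\begin{lemma}\label{lem.splitting}
Let $\mu$ be a nonatomic symmetric measure of mass at most one and let $\rho$ be any measure. There is a Borel set $Y \subset (0,\infty)$ such that, with $\mu_Y = \mu|_{Y \cup -Y}$ and $\nu = \mu - \mu_Y$,
$$\int \rho \wedge (\delta_e * \mu) \, d\mu^{*k}(e) \approx \int \rho \wedge (\delta_e * \mu_Y) \, d\nu^{*k}(e) \quad\text{for all}\;\; k \geq 1 \; .$$
\end{lemma}
\begin{proof}
Define the measure $\kappa_k = (\rho \wedge (\delta_{s(y)} * \mu))(dt) \, \mu^k(dy)$ on $\R \times \R^k$. Since $\kappa_k \leq \rho \times \mu^k$, it disintegrates over $\rho$ into measures $\kappa_{k,t} \leq \mu^k$. Its image under $(t,y) \mapsto (t-s(y),y)$ is at most $\mu^{k+1}$. The two measures in the lemma have $\rho$-densities $\|\kappa_{k,t}\|$ and
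$$g_{k,Y}(t) = \kappa_{k,t}\bigl( \{ y : |t-s(y)| \in Y \text{ and } |y_i| \notin Y \text{ for all } i \} \bigr) \; .$$
The Borel sets $Y$ form a complete metric space for $d(Y,Y') = \mu(Y \triangle Y')$, and $Y \mapsto g_{k,Y} \in L^1(\rho)$ is continuous. Hence
$$O_{k,j} = \bigl\{ Y : \rho(\{ t : \kappa_{k,t} \neq 0 , \; g_{k,Y}(t) = 0 \}) < 1/j \bigr\}$$
is open. By the Baire category theorem, it suffices to prove that $O_{k,j}$ is dense.

Fix $Y$ and $\eps \in (0,1/2)$. Define a random set $Y_N$ by treating the dyadic intervals of length $2^{-N}$ independently. Each is added to $Y$ with probability $\eps$, removed from $Y$ with probability $\eps$, and otherwise left alone. The expectation of $d(Y,Y_N)$ is at most $\eps$.

For a.e.\ $t$ with $\kappa_{k,t} \neq 0$, the image of $\kappa_{k,t}$ under $y \mapsto (|t-s(y)|,|y_1|,\ldots,|y_k|)$ has nonatomic marginals and is carried by points with distinct coordinates. For every $L$, its support thus contains $L$ points whose $L(k+1)$ coordinates are distinct and not dyadic. For large $N$, these coordinates lie in distinct dyadic intervals, and then $g_{k,Y_N}(t) = 0$ has probability at most $(1-\eps^{k+1})^L$. So this probability tends to zero as $N \to \infty$. By dominated convergence and Markov's inequality, for large $N$ some realization of $Y_N$ belongs to $O_{k,j}$ and satisfies $d(Y,Y_N) \leq 2\eps$.
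\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.absorption}]
Let $\mu_c$ be the continuous part of $\mu$ and put $\rho = \mu^\infty$. Define
$$\beta_c = \sum_{k \geq 1} 2^{-k}\mu_c^{*k} \quad\text{and}\quad \mu' = \int \rho \wedge (\delta_e * \mu_c) \, d\beta_c(e) \; .$$
We first prove that
\begin{equation}\label{eq.absorb}
\Gamma(\mu,m) \iso \Gamma(\mu,m) * \Gamma(\mu',\infty) \; .
\end{equation}
We may assume that $\mu' \neq 0$. Apply Lemma \ref{lem.splitting} to $\mu_c$ to get $Y$ and $\nu$, and define $\beta$ from $\nu$ as above. The continuous part of the representation decomposes as $H \oplus K \oplus \overline{K}$, where $H$ has spectral measure $\nu$ and $K$ has spectral measure $\sigma = \mu_c|_Y$. Put
$$\sigma_1 = \int (\delta_{-e} * \rho) \wedge \sigma \, d\beta(e) \quad\text{and}\quad \sigma_2 = \int \rho \wedge (\delta_e * \sigma) \, d\beta(e) \; .$$
Then $\sigma_1 \prec \sigma$ and, by the choice of $Y$, $\mu' \approx \sigma_2 + \sigma_2^\op$.

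All the measures in the first integral are dominated by $\sigma$. By Fubini's theorem, almost all of them are absolutely continuous w.r.t.\ $\sigma_1$. So $\rho \wedge (\delta_e * \sigma) \prec \delta_e * \sigma_1$ for $\beta$-a.e.\ $e$, and every nonzero $\sigma' \prec \sigma_2$ is linked to $\sigma_1$.

Next, let $0 \neq \sigma' \prec \sigma_1$. The measures $\rho_e = \rho \wedge (\delta_e * \sigma')$ are dominated by $\rho$ and are nonzero for a set of $e$ of positive $\beta$-measure. By Fubini's theorem, $\rho_e \not\perp \rho_{e'}$ for a set of pairs $(e,e')$ of positive measure. For these pairs, $\delta_{e-e'} * \sigma' \not\perp \sigma'$. Since $\beta$ is symmetric and $\beta * \beta \prec \beta$, the measure $\sigma'$ is linked to itself.

Lemma \ref{lem.intertwiners} now gives $X(\sigma_1) \cong X(\sigma_1) \oplus X(\sigma_2)^{\oplus\infty}$. Since $L^2(\sigma_1) \subset K$, also $X_P(K) \cong X_P(K \oplus L^2(\sigma_2)^{\oplus\infty})$. We apply Lemma \ref{lem.generators} with $p = 1$ and take the free product with the almost periodic part. This proves \eqref{eq.absorb}.

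If $\mu$ has no atom outside $0$, then $\rho \approx \delta_0 + \beta_c$ and $\mu' \approx \mu^\flat$. The right hand side of \eqref{eq.absorb} is then $\Gamma(\mu^\sharp,m^\sharp)$, except for the multiplicity at $0$ in the exceptional case. That multiplicity can be made infinite because $L(\F_{m(0)}) \cong L(\F_\infty)$ by \cite{OAI26,Sh26}.

Assume that the atoms of $\mu$ generate a group $\Lambda \neq \{0\}$, and let $\delta_\Lambda$ be a symmetric atomic probability measure whose set of atoms is $\Lambda$. By \cite[Theorem 4.1]{HSV16}, $\Gamma(\mu,m) \iso \Gamma(\mu_1,\infty)$ with $\mu_1 = \mu * \delta_\Lambda$. We have $\mu_1^\infty \approx \rho \approx \delta_\Lambda + \beta_c * \delta_\Lambda$. In the integral \eqref{eq.sharp}, the first summand contributes the class of $\mu_1$ and the second contributes the class of $\mu_1'$. So \eqref{eq.absorb}, applied to $\mu_1$, gives $\Gamma(\mu,m) \iso \Gamma(\mu^\sharp,\infty)$.

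For the last statement, write $M = \Gamma(\mu,m) = \Gamma(H_0 \oplus K \oplus \overline{K})$ and $P = \Gamma(H_0) = L(\F_\infty)$. We may assume that $K \neq 0$. Take a projection $p \in P$ of trace $c^{-1/2}$. Then $Q = pPp \cong P$ by \cite{Ra91}. The $Q \ovt Q^\op$-module $pL^2(P) \ot L^2(P)p$ has dimension $c$, so that $pX_P(K)p \cong X_Q(K^{\oplus c})$. By Lemma \ref{lem.generators}, $pMp \cong \Gamma(\mu,c\,m)$. Since $M$ is a type III factor, $M \cong pMp$.
\end{proof}

\section{Rigidity of state preserving isomorphisms}\label{sec.rigidity}

Fix a symmetric probability measure $\rho$ with $\rho(\{0\}) > 0$ and $\rho * \rho \prec \rho$. Choose a Borel function $h$ such that $h(\cdot,e) = d\rho/d(\rho + \delta_e * \rho)$ for every $e$, and put
$$\cT = \{ (u,e) \in \R^2 : h(u+e,e) > 0 \} \; , \qquad \cT_e = \{ u : (u,e) \in \cT \} \; .$$
For every $e$, we have
\begin{equation}\label{eq.T}
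\delta_e * (\rho|_{\cT_e}) \prec \rho \quad\text{and}\quad \rho(e + (\R \setminus \cT_e)) = 0 \; .
\end{equation}
So a measure $\kappa \prec \rho^2$ is carried by $\cT$ if and only if its image under $(u,e) \mapsto (u+e,e)$ is absolutely continuous w.r.t.\ $\rho^2$.

Call a Borel set $I \subset \R$ an \emph{ideal} if $\rho|_I * \rho$ is carried by $I$. Finite intersections of ideals are ideals. The complement $I_{\rm c}$ of the atoms of $\rho$ is an ideal, and so is any set $\Iac \subset I_{\rm c}$ such that $\rho|_{\Iac}$ is the absolutely continuous part of $\rho$. We put $\Isc = I_{\rm c} \setminus \Iac$. By \eqref{eq.T}, every $\cT_e$ is an ideal.

Choose a countable family $\cI$ of ideals that contains $\R$, $I_{\rm c}$ and $\Iac$, is closed under finite intersections, and is dense among all ideals in the measure algebra of $\rho$. The \emph{type} of $u \in \R$ is $z(u) = \{ I \in \cI : u \in I \}$. Every ideal is $z$-measurable modulo null sets. Hence there is a Borel function $\Psi$ such that, for $\rho^2$-a.e.\ $(u,e)$,
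\begin{equation}\label{eq.types}
1_\cT(u,e) = \Psi(z(u),e) \quad\text{and}\quad z(u) \subset z(u+e) \; .
\end{equation}

\begin{lemma}\label{lem.weil}
The set of $(u,e) \in \cT$ with $u+e \in \Isc$ and $z(u+e) = z(e)$ is $\rho^2$-null.
\end{lemma}
\begin{proof}
Assume not. Changing variables to $x = u+e$, we find that the set of $(x,e)$ with $x \in \Isc$, $z(x) = z(e)$ and $(x,-e) \in \cT$ has positive $\rho^2$-measure. Only countably many fibers of $z$ have positive measure. So there is a fiber $Z \subset \Isc$ such that this set meets $Z \times Z$ in positive measure. By \eqref{eq.types} and \eqref{eq.T}, the set of $e \in Z$ with $\delta_{-e} * \rho|_Z \prec \rho$ has positive measure. By Lusin's theorem, it contains a compact set $C$ with $\rho(C) > 0$ on which $e \mapsto \delta_{-e} * \rho|_Z \in L^1(\rho)$ is norm continuous.

By uniform continuity, $\|\delta_e * \rho|_Z - \rho|_Z\| \to 0$ as $e \to 0$ within $C - C$. The same then holds for $f\rho|_Z$ with $f \in C_c(\R)$ and, by approximation, for $\sigma = \rho(C)^{-1}\rho|_C$. The function $d(e) = \|\delta_e * \sigma - \sigma\|$ is subadditive, and $d(e) < 2$ implies that $e \in C - C$. Choose $\delta > 0$ such that $d \leq 1/2$ on $(C-C) \cap [0,\delta]$. If $e > 0$ belongs to this set, then by induction so does every multiple $je \leq \delta$. Since $C$ is infinite and compact, there are arbitrarily small such $e$, and therefore $[0,\delta] \subset C - C$. It follows that $d(e) \to 0$ as $e \to 0$ in $\R$. So $\sigma$ is a norm limit of its convolutions with an approximate identity of $L^1(\R)$. Thus $\sigma \prec \lambda$, contradicting $C \subset \Isc$.
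\end{proof}

Let $H$ have spectral measure $\nu \prec \rho$ and let $\pr_k$ be the projection of $\cF(H)$ onto $H^{\ot k}$. For $x \in \Gamma(H)$, the joint spectral measure of $\pr_k x\Om$ for the $k$ copies of $A$ is a measure on $\R^k$ that is absolutely continuous w.r.t.\ $\nu^k$. A property holds for \emph{almost every word of $x$} if it holds a.e.\ for each of these measures. Sums over disjoint blocks of letters of a word have a joint distribution that is absolutely continuous w.r.t.\ a power of $\rho$. This includes empty blocks, because $\rho(\{0\}) > 0$.

\begin{lemma}\label{lem.cut}
Let $K$ and $H$ be orthogonal representations whose spectral measures are absolutely continuous w.r.t.\ $\rho$. Let $\Phi : \Gamma(K) \to \Gamma(H)$ be completely bounded, and assume that $\Phi(W(f(A)\xi))\Om = f(A)\Phi(W(\xi))\Om$ for all $\xi \in K^\bd$ and bounded Borel functions $f$. Let $\xi \in K^\bd$. For almost every word $y \in \R^k$ of $\Phi(W(\xi))$ and every $0 \leq j \leq k$, the sums $u = y_1 + \cdots + y_j$ and $v = y_{j+1} + \cdots + y_k$ satisfy $(u,v) \in \cT$ or $(v,u) \in \cT$.
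\end{lemma}
\begin{proof}
Since $\cT_0$ is conull, we may assume that $j \geq 1$ and $l = k-j \geq 1$. Define
$$\Theta(x) = \pr_j x \pr_l - (\pr_{j-1} x \pr_{l-1}) \ot 1_H \; \in \; B(H^{\ot l},H^{\ot j}) \quad\text{for}\;\; x \in \Gamma(H) \; .$$
This map is normal and completely bounded. For $\zeta \in H^{\ot j}$ and $\eta \in (H_{[-R,R]})^{\ot l}$, we have
\begin{equation}\label{eq.flatten}
\langle \Theta(x) F\eta, \zeta \rangle = \langle x\Om, \zeta \ot \eta \rangle \; .
\end{equation}
Indeed, this follows from \eqref{eq.wick} when $x$ is a Wick operator, and in general by normality.

Fix $\zeta$ and $\eta$, with $R$ so large that $\xi \in K_{[-R,R]}$. Let $\mu_\xi$ be the spectral measure of $\xi$. Define the complex measure $\omega$ on $\R^2$ by
$$\omega(B \times B') = \langle \Phi(W(\xi))\Om, 1_B(A)\zeta \ot 1_{B'}(A)\eta \rangle \; .$$
Take $f \in C_c(\R^2)$ and $\delta > 0$. For $i,i' \in \Z$ and $\eps \in \{0,1\}$, put $B_i = [i\delta,(i+1)\delta)$ and $\xi^\eps_{ii'} = f(i\delta,i'\delta) \, 1_{B_{i+i'+\eps}}(A)\xi$. Since $B_i + B_{i'} = B_{i+i'} \cup B_{i+i'+1}$, formula \eqref{eq.flatten} gives
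$$\sum_{i,i'} f(i\delta,i'\delta) \, \omega(B_i \times B_{i'}) = \sum_\eps \sum_{i,i'} \bigl\langle \Theta(\Phi(W(\xi^\eps_{ii'}))) \, F1_{B_{i'}}(A)\eta , 1_{B_i}(A)\zeta \bigr\rangle \; .$$
Note that $\sum_i \|1_{B_i}(A)\zeta\|^2 = \|\zeta\|^2$ and $\sum_{i'} \|F1_{B_{i'}}(A)\eta\|^2 = \|F\eta\|^2$. For fixed $\eps$, the vectors in one row or one column of the matrix $[\xi^\eps_{ii'}]$ have disjoint spectral supports. Estimating creation and annihilation parts separately, we get
$$\bigl\| [W(\xi^\eps_{ii'})] \bigr\| \leq \sup_{i'} \Bigl( \sum_i \|\xi^\eps_{ii'}\|^2 \Bigr)^{1/2} + \exp(R/2) \, \sup_i \Bigl( \sum_{i'} \|\xi^\eps_{ii'}\|^2 \Bigr)^{1/2} \; .$$
Letting $\delta \to 0$, we find a constant $c$, independent of $f$, such that
\begin{equation}\label{eq.slices}
\Bigl| \int f \, d\omega \Bigr|^2 \leq c \, \sup_v \int |f(t-v,v)|^2 \, d\mu_\xi(t) + c \, \sup_u \int |f(u,t-u)|^2 \, d\mu_\xi(t) \; .
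\end{equation}

Let $N$ be the set of $(u,v)$ with $(u,v) \notin \cT$ and $(v,u) \notin \cT$. By \eqref{eq.T}, all the sets $\{t : (t-v,v) \in N\}$ and $\{t : (u,t-u) \in N\}$ are $\rho$-null, hence $\mu_\xi$-null. Let $C \subset N$ be compact and choose $f_q \in C_c(\R^2)$ decreasing to $1_C$. For $f = f_q$, the two integrals on the right of \eqref{eq.slices} are compactly supported continuous functions of $v$, resp.\ $u$, that decrease to zero. By Dini's theorem, they do so uniformly. Hence $\omega(C) = 0$, and by regularity $|\omega|(N) = 0$. The vectors $\zeta \ot \eta$ are total in $H^{\ot k}$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.rigidity}]
Write $M_1 = \Gamma(K)$ and $M_2 = \Gamma(H)$, and put $P_1 = \Gamma(K_0)$ and $P_2 = \Gamma(H_0)$. In both cases of the proposition, $p_i \in P_i$ and $1$ is a finite sum of elements $v_jv_j^*$ with $v_j \in P_ip_i$. Let $\theta : p_1M_1p_1 \to p_2M_2p_2$ be the given isomorphism. Then $V(x\Om) = \theta(x)\Om$ defines a multiple of a unitary $p_1\cF(K)p_1 \to p_2\cF(H)p_2$ that commutes with $A$. The spectral measures of $A$ on these spaces are $\mu^\infty$ and $\nu^\infty$, so that $\mu^\infty \approx \nu^\infty$. We take $\rho = \nu^\infty$.

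Fix $a \in p_1P_1$, $b \in P_1p_1$ and $\xi \in K^\bd$ with nonatomic spectral measure. Put $x = \theta(aW(\xi)b)$.

{\bf Step 1.} Almost every word $y$ of $x$ has a letter with $z(y_i) = z(s(y))$.

Let $I$ be an ideal with $0 \notin I$, and let $I'$ be its complement. A letter in $I$ a.e.\ forces the sum of the letters to be in $I$. So $1_{I'}(A)\cF(H) \subset \cF(H_{I'})$. The subspace $\cF(H_{I'})$ is invariant under the operators $W_r(\eta)$ with $\eta \in (H_{I'})^\bd$, and it is the closed span of their products applied to $\Om$. Hence every $x' \in M_2$ with $x'\Om \in \cF(H_{I'})$ leaves $\cF(H_{I'})$ invariant. This applies to $x' = \theta(a'W(\xi')b')$ for all $a' \in p_1P_1$, $b' \in P_1p_1$ and $\xi' \in (K_{I'})^\bd$. Products of the operators $a'W(\xi')b'$, applied to $p_1\Om$, span a dense subspace of $p_1\cF(K_{I'})p_1$. So $V$ maps this space into $\cF(H_{I'})$. By symmetry,
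$$V(p_1\cF(K_{I'})p_1) = p_2\cF(H_{I'})p_2 \; .$$
The vector $1_I(A) \, aW(\xi)b\Om = aW(1_I(A)\xi)b\Om$ is orthogonal to $\cF(K_{I'})$. Since $\cF(H_{I'})$ is a $P_2$-bimodule, it follows that $1_I(A)x\Om$ is orthogonal to $\cF(H_{I'})$. This says that almost every word with $s(y) \in I$ has a letter in $I$. The same is trivially true when $0 \in I$, because then $I$ is conull.

By \eqref{eq.types}, $z(y_i) \subset z(s(y))$ for all $i$. If all these inclusions were strict, we could choose $I_i \in \cI$ containing $s(y)$ but not $y_i$. Then $\bigcap_i I_i \in \cI$ would contain $s(y)$ but none of the letters. This proves Step 1.

{\bf Step 2.} Fix $k$ and $i$, and restrict to the words $y \in \R^k$ of $x$ with $s(y) \in \Isc$ and $z(y_i) = z(s(y))$. Put $e = s(y) - y_i$. The distribution of $s(y)$ is absolutely continuous w.r.t.\ $\nu^\sharp$. On the set where $e \neq 0$, it is absolutely continuous w.r.t.\ $\nu^\flat$.

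Let $u$ and $v$ be the sums of the letters to the left and to the right of $y_i$. All assertions below hold a.e. By \eqref{eq.types}, the points $y_i$, $y_i + u$, $y_i + v$ and $s(y)$ have the same type. By Lemma \ref{lem.weil}, we have $(u,y_i+v) \notin \cT$ and $(v,y_i+u) \notin \cT$. We apply Lemma \ref{lem.cut} to $\Phi = \theta(a \cdot b)$, cutting just before and just after $y_i$. It gives
$$(y_i + v, u) \in \cT \quad\text{and}\quad (y_i + u, v) \in \cT \; .$$
Since $z(y_i+v) = z(y_i)$, the first relation and \eqref{eq.types} imply that $(y_i,u) \in \cT$. The distribution of $(y_i,u,v)$ is absolutely continuous w.r.t.\ $\rho^3$. By \eqref{eq.T}, so is that of $(y_i+u,u,v)$ and then, by the second relation, that of $(s(y),u,v)$. Conditionally on $e = u+v$, the distribution of $s(y)$ is therefore absolutely continuous w.r.t.\ $\rho$. It is also absolutely continuous w.r.t.\ $\delta_e * \nu$, because the distribution of $(y_i,e)$ is absolutely continuous w.r.t.\ $\nu \times \rho$. Integrating over $e$ proves Step 2.

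{\bf Step 3.} We have $\mu \prec \nu^\sharp$.

Take $a = b = p_1$. The distribution of $s(y)$ over all words of $x$ is then a nonzero multiple of the spectral measure of $\xi$. By Steps 1 and 2, $\mu|_{\Isc} \prec \nu^\sharp$. If $\mu(\Iac) > 0$, Step 1 gives $\nu(\Iac) > 0$, so that $\lambda \prec \nu^\flat$ by \eqref{eq.ac}. It remains to consider atoms. If $\rho$ has an atom outside $0$, then so has $\nu$, and every atom of $\rho$ is an atom of $\nu^\sharp$. Otherwise, $P_1$ and $P_2$ are the centralizers and $\theta(p_1P_1p_1) = p_2P_2p_2$. In that case,
\begin{equation}\label{eq.zero}
\min(\dim K_0,2) = \min(\dim H_0,2) \; ,
\end{equation}
which completes Step 3.

{\bf Step 4.} The multiplicities satisfy $\vphi(p_1)^{-2} m \leq \vphi(p_2)^{-2} n^\sharp$.

We may assume that $\rho$ has no atom outside $0$, since otherwise $n^\sharp = \infty$. The inequality at $0$ follows from \eqref{eq.zero}. Let $B$ be the set of nonzero points where $d\nu^\flat/d\nu^\sharp$ vanishes. Then $n^\sharp = \infty$ outside $B \cup \{0\}$, and $n^\sharp = n$ on $B$. As in Step 3, $\mu(B \cap \Iac) = 0$. Take $\xi \in (K_B)^\bd$. Since $\nu^\flat(B) = 0$, Steps 1 and 2 show that almost every word of $x$ has a letter $y_i$ such that the other letters add up to $0$. Since $\nu$ has no atom outside $0$, these other letters are a.e.\ all zero. We have proved that
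$$V\bigl( p_1X_{P_1}(K_B)p_1 \bigr) \subset p_2X_{P_2}(H_B)p_2 \; .$$
Identify $Q = p_1P_1p_1$ with $p_2P_2p_2$ through $\theta$. Then $V$ is an embedding of modules over the finite von Neumann algebra $Q \ovt L^\infty(B,\rho) \ovt Q^\op$. The center valued dimensions of the two modules are $\vphi(p_1)^{-2}m$ and $\vphi(p_2)^{-2}n$, where $m$ and $n$ are extended by zero off the parts of $\rho$ that are equivalent to $\mu$ and $\nu$. The inequality follows.
\end{proof}

\section{Uniqueness of the free quasi-free state}\label{sec.states}

The exceptional case of Proposition \ref{prop.unique} goes back to \cite[Theorem 5.3]{HSV16}. We give a proof that covers both cases and does not use the continuous core.

\begin{proof}[Proof of Proposition \ref{prop.unique}]
Identify $M_1 = \Gamma(K)$ and $M_2 = \Gamma(H)$ with a single factor $M$, and call the two free quasi-free states $\psi$ and $\vphi$. Note that the centralizer $M^\psi$ is a factor. We work on $L^2(M) = \cF(H)$, and $\Delta$ denotes the modular operator of $\vphi$. By uniqueness of the standard form, we also identify $L^2(M)$ with $\cF(K)$, whose vacuum becomes the vector $\xi_\psi$ representing $\psi$ in the positive cone. Put $w_t = [D\psi : D\vphi]_t$ and $D_t = w_t\Delta^{it}$.

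It suffices to prove that the unitary group $D$ has an eigenvector. Indeed, let $D_t\zeta = \exp(itc)\zeta$ with $\zeta \neq 0$. Uniqueness of the polar decomposition $\zeta = v|\zeta|$ gives $w_t\sigma_t^\vphi(v) = \exp(itc)v$. Then $p_1 = vv^* \in M^\psi$ and $p_2 = v^*v \in M^\vphi$. The isomorphism $\Ad v : p_2Mp_2 \to p_1Mp_1$ intertwines the modular groups. Since these algebras are factors, it preserves the states.

Put $\Mtil = \Gamma(H \oplus H)$ and view $M$ as the first copy of $\Gamma(H)$. Let $e_M$ be the projection onto $L^2(M)$. The rotation of $H \oplus H$ over the angle $s$ induces a unitary on $L^2(\Mtil)$ and an automorphism of $\Mtil$, both denoted by $\al_s$. They commute with the modular data of the vacuum state, which we still denote by $\vphi$. Since $e_M\al_s = \cos^k s$ on $H^{\ot k}$, we have
\begin{equation}\label{eq.transversal}
\|\al_s\eta - \eta\|^2 \leq 2 \, \|(1-e_M)\al_s\eta\|^2 \quad\text{for}\;\; \eta \in L^2(M) , \; |s| \leq \pi/2 \; .
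\end{equation}
Moreover,
\begin{equation}\label{eq.coarse}
L^2(\Mtil) \ominus L^2(M) = L^2(M) \ot \cW \ot L^2(M) \; ,
\end{equation}
where $\cW$ is spanned by the tensors that begin and end in the second copy of $H$.

Define the unitary groups $V_s(t) = \al_s(w_t) \, Jw_tJ \, \Delta^{it}$ on $L^2(\Mtil)$. Then $V_0$ is the modular group of the faithful state on $\Mtil$ given by $\xi_\psi$, and it fixes $\xi_\psi$. Therefore,
\begin{equation}\label{eq.Vs}
V_s(t) \, x\xi_\psi = \al_s(w_t)\sigma_t^\vphi(x)w_t^* \, \xi_\psi \quad\text{for all}\;\; x \in \Mtil \; .
\end{equation}
The function $d_s(t) = \|V_s(t)\xi_\psi - \xi_\psi\| = \|(w_t^* - \al_s(w_t^*))\xi_\psi\|$ is subadditive in $t$.

{\bf Claim.} Let $K' \subset K$ be a subrepresentation such that $K'_{[-R,R]}$ is infinite dimensional for some $R$. There are $s_0 > 0$ and a strong neighborhood $\mathcal{V}$ of $1$ in the unitary group of $K'$ such that $d_s(t) \leq 1/4$ whenever $|s| \leq s_0$ and $U_t|_{K'} \in \mathcal{V}$.

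Choose $N$ with $\sqrt{2N-2} - 2\exp(R/2) \geq 1$ and orthonormal vectors $\xi_1,\ldots,\xi_N \in K'_{[-R,R]}$. Using the creation operators of $\cF(K)$, put $x_i = W(\xi_i)$, and let $y_i \in M$ be the element whose right action is $W_r(\xi_i)$. Then $x_i\xi_\psi = \xi_i = \xi_\psi y_i$. For $\zeta \in \cF(K) \ot \cF(K)$, we have
$$\sum_i \|(\ell(\xi_i) \ot 1 - 1 \ot r(\xi_i))\zeta\|^2 \geq (2N-2)\|\zeta\|^2 \; ,$$
because $\|\sum_i \ell(\xi_i)^* \ot r(\xi_i)\| \leq 1$. The columns $(\ell(S\xi_i)^*)_i$ and $(r(F\xi_i)^*)_i$ have norm at most $\exp(R/2)$. So $\|\zeta\|^2 \leq \sum_i \|x_i\zeta - \zeta y_i\|^2$ in the coarse $M$-bimodule. Using \eqref{eq.coarse} and conjugating the first leg by $\Delta^{it}$, we get
\begin{equation}\label{eq.gap}
\|\zeta\|^2 \leq \sum_i \|\sigma_t^\vphi(x_i)\zeta - \zeta y_i\|^2 \quad\text{for all}\;\; \zeta \in L^2(\Mtil) \ominus L^2(M) , \; t \in \R \; .
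\end{equation}
Put $\eta_t = w_t^*\xi_\psi = Jw_tJ\Delta^{it}\xi_\psi$. The first expression gives $\sigma_t^\vphi(x_i)\eta_t - \eta_ty_i = w_t^*(U_t\xi_i - \xi_i)$. For all $x \in \Mtil$, the two expressions give $\|\eta_t x\| = \|\xi_\psi x\|$ and $\|\sigma_t^\vphi(x)\eta_t\| = \|x\xi_\psi\|$. Hence
$$\|\sigma_t^\vphi(x_i)(\al_s\eta_t) - (\al_s\eta_t)y_i\| \leq \|U_t\xi_i - \xi_i\| + \|(\al_{-s}(x_i) - x_i)\xi_\psi\| + \|\xi_\psi(\al_{-s}(y_i) - y_i)\| \; .$$
The last two terms do not depend on $t$ and tend to zero as $s \to 0$. Since $e_M$ is $M$-bimodular, the same bound holds for $(1-e_M)\al_s\eta_t$. The claim now follows from \eqref{eq.gap}, \eqref{eq.transversal} and the inequality $d_s(t) \leq \|\al_s\eta_t - \eta_t\| + \|\al_s\xi_\psi - \xi_\psi\|$.

In the exceptional case, we apply the claim to $K' = K_0$. In the split case, we apply it to $L^2(\sigma_1)$ and $L^2(\sigma_2)$ and use subadditivity. In both cases, we find $s = \pi/(2j)$, with $j$ a positive integer, such that $d_s(t) \leq 1/2$ for all $t \in \R$.

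For $s' \in \R$, let $E_{s'}$ be the space of $v \in \Mtil$ satisfying $\al_{s'}(w_t)\sigma_t^\vphi(v) = vw_t$ for all $t$. By \eqref{eq.Vs}, this means that $v\xi_\psi$ is $V_{s'}$-invariant. A $\sigma$-weak cluster point $v$ of the averages of $\al_s(w_t)w_t^*$ over $[0,T]$, as $T \to \infty$, belongs to $E_s$ and satisfies $\|v\xi_\psi - \xi_\psi\| \leq 1/2$. So $E_s \neq 0$.

Assume that $D$ has no eigenvector. Then neither has its tensor product with any other representation. On \eqref{eq.coarse}, we have $V_0(t) = D_t \ot \Delta^{it} \ot JD_tJ$. So all $V_0$-invariant vectors lie in $L^2(M)$ and $E_0 = M^\psi$. It follows that $v^*v \in M^\psi$ and $vv^* \in \al_{s'}(M^\psi)$ for all $v \in E_{s'}$. Take nonzero $v \in E_s$ and $v' \in E_{s'}$. For every $a \in M^\psi$, the element $\al_{s'}(va)v'$ belongs to $E_{s+s'}$. It vanishes only if $v^*v \, a \, \al_{-s'}(v'(v')^*) = 0$. Since $M^\psi$ is a factor, we can choose $a$ so that this is not the case. By induction, $E_{\pi/2} \neq 0$.

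On the other hand, $\al_{\pi/2}(M)$ is the second copy of $\Gamma(H)$. Split off from each tensor its maximal initial segment in the second copy of $H$ and its maximal final segment in the first copy. This gives $L^2(\Mtil) = L^2(M) \ot \cW' \ot L^2(M)$ with $V_{\pi/2}(t) = D_t \ot \Delta^{it} \ot JD_tJ$. So $V_{\pi/2}$ has no nonzero invariant vector. This contradiction shows that $D$ has an eigenvector.
\end{proof}

\end{document}
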